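\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}

\begin{document}

\title[Colliding holes and rational independence of lengths]{Colliding holes and rational independence of lengths of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on a generic closed hyperbolic surface of any genus $g\ge2$, almost all closed geodesics of length at most $L$ have lengths linearly independent over $\QQ$, the hyperelliptic pairs in genus two being counted once. We also prove that almost every element of the free group of rank two is determined by its Fricke trace polynomial up to conjugation, inversion and reversal. The proofs start from the Chekhov--Mazzocco collision of holes, in which a geodesic function factorises into $\lambda$-lengths of arcs. We study this limit near the complex locus where one $\lambda$-length vanishes and read the curve, letter by letter, from the expansion of a branch point of its length.
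\end{abstract}

\section{Introduction}

In this paper we study linear relations between lengths of closed geodesics on a hyperbolic surface. In variable curvature such relations can be destroyed by perturbing one geodesic at a time. A hyperbolic metric has only $6g-6$ parameters, and some relations hold on the whole Teichm\"uller space $\mathfrak T_g$. Horowitz \cite{Hor} found arbitrarily large families of non-conjugate words in two $SL_2$ matrices with identical traces, and Randol \cite{Ran} deduced that every hyperbolic length spectrum has unbounded multiplicity. We ask whether a typical geodesic takes part in such relations.

Call a point of $\mathfrak T_g$ \emph{generic} if every rational linear relation between lengths that holds at this point holds identically. The non-generic points form a countable union of proper analytic subsets.

\medskip
\noindent{\bf Theorem A.} Let $X$ be a generic closed hyperbolic surface of genus $g\ge2$. There is $\kappa>0$ such that, for every $L$, one can discard a proportion $O(L^{-\kappa})$ of the primitive unoriented closed geodesics of length at most $L$ so that the lengths of the remaining ones are linearly independent over $\QQ$. For $g=2$, a geodesic and its hyperelliptic image are counted once.
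\medskip

Thus both the number of distinct lengths up to $L$ and the dimension of their $\QQ$-span are asymptotic to $e^L/4L$ for $g=2$ and to $e^L/2L$ for $g\ge3$. We derive all genera from a single statement about Horowitz's original setting, the free group of rank two, where we obtain the following.

\medskip
\noindent{\bf Theorem B.} For some $\kappa>0$, all but a proportion $O(n^{-\kappa})$ of the conjugacy classes $w$ of cyclic length $n$ in the free group of rank two have the following property: every word with the same trace polynomial as $w$ is conjugate to $w$, to its reverse, or to the inverse of one of these. The number of distinct trace polynomials of classes of length $n$ is therefore asymptotic to $3^n/4n$.
\medskip

Our starting point is the surgery of Chekhov and Mazzocco \cite{CM}. When two sides of a hole collide, an edge matrix drops to rank one and a geodesic function becomes a product of $\lambda$-lengths of arcs. This product forgets the order of the arcs. We recover the order by letting one $\lambda$-length tend to zero together with the collision parameter $\eps$. Each passage of the curve along that arc then creates a branch point of the length function, and the coefficient of $\eps^r$ in the position of this point records the letters met $r$ steps before and after the passage. The main difficulty is that in rank two an arc is essentially one integer, so we cannot count on any arc being traversed only once. We therefore use four collisions, along arcs of different frequencies.

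Let us recall the earlier work closest to ours. Leading coefficients of trace polynomials were already used in \cite{Hor}. Ginzburg and Rudnick \cite{GR} determined the trace equivalence classes of words in two letters whose exponents satisfy a non-singularity condition; such words have density zero. Leininger \cite{Lei} compared trace equivalence with topological equivalences of curves, and Kapovich \cite{Kap} has recently studied the degree and size of trace polynomials of random words. Hao \cite{Hao}, who notes that the average multiplicity is largely unknown, proved that a generic surface of genus $g\ge3$ has at least $e^{(\delta-o(1))L}$ distinct lengths up to $L$, where $\delta<1$ is the critical exponent of a certain free subgroup.

Several of our tools are borrowed. Independence of lengths is deduced from the distinctness of quadratic fields, as is customary for arithmetic groups \cite{Rud,PR}. The maps from surface groups to free groups are those of Baumslag \cite{Bau}. Our equation for a branch point is modelled on the matching of two Weyl functions at a localised eigenvalue of a Jacobi matrix.

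The plan is the following. Section~\ref{s:facts} collects standard facts. In Section~\ref{s:gates} we analyse a collision with a vanishing $\lambda$-length. In Section~\ref{s:typ} we define typical words and reconstruct them from their discriminants; this part is deterministic. In Section~\ref{s:count} we show that almost all geodesics give typical words and prove the two theorems.

\section{Standard facts on geodesic functions, collisions and counting}\label{s:facts}

\subsection{Geodesic functions and their discriminants}

Let $F=\langle a,t\rangle$ be free and let $\iota$ be the automorphism inverting $a$ and $t$. Inversion and $\iota$ generate a group $V$ of order four acting on cyclic words. Their product is the reversal, and all of $V$ preserves traces.

Let $\Gamma$ be $F$ or a closed orientable surface group of genus $g\ge2$. The variety $\Hom(\Gamma,SL_2(\CC))$ is irreducible \cite{RBC} and is smooth at irreducible representations. Put $D_\gamma=(\tr\gamma)^2-4$, and write $\gamma\sim\gamma'$ if $D_\gamma D_{\gamma'}$ is a square in the function field of this variety.

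\begin{lemma}\label{lm:fields}
{\rm(i)} If nontrivial elements $\gamma_i$ of a surface group are pairwise inequivalent, their length functions on $\mathfrak T_g$ are linearly independent over $\QQ$.

{\rm(ii)} If $\varphi:\Gamma\to F$ is onto and $\gamma\sim\gamma'$, then $D_{\varphi\gamma}D_{\varphi\gamma'}$ is the square of a regular function on $SL_2(\CC)^2$.
\end{lemma}

\begin{proof}
(i) Fuchsian representations form a totally real submanifold of maximal dimension. A relation $\sum n_i\ell_{\gamma_i}=0$ therefore gives $\prod\mu_i^{2n_i}=1$, where the eigenvalues $\mu_i$ lie in the field $\mathbb L$ obtained by adjoining the $\sqrt{D_{\gamma_i}}$. The Galois group sends $\mu_i$ to $\mu_i^{\pm1}$ according to pairwise distinct characters. So the $\mu_i$ are nonzero vectors in distinct eigenspaces of $\mathbb L^\times\otimes\QQ$, and all $n_i$ vanish.

(ii) A rational function whose square is regular is regular at smooth points. Apply this first at irreducible representations factoring through $\varphi$, and then on $SL_2(\CC)^2$.
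\end{proof}

\subsection{The collision limit}

In shear coordinates an edge carries the matrix $\left(\begin{smallmatrix}0&-e^{Z/2}\\ e^{-Z/2}&0\end{smallmatrix}\right)$, which is proportional to
\[
J=\begin{pmatrix}0&-1\\ \eps&0\end{pmatrix},\qquad \eps=e^{-Z}.
\]
The collision of \cite{CM} is the limit $\eps\to0$. The limiting matrix $J_0$ has rank one, whence
\begin{equation}\label{eq:CM}
\tr(F_1J_0F_2J_0\cdots F_mJ_0)=\prod_i\tr(F_iJ_0).
\end{equation}
The factors, which are up to sign the lower left entries of the $F_i$, are the $\lambda$-lengths of the arcs into which the curve breaks.

\subsection{Counting closed geodesics}

Let $\Gamma$ act on the universal cover of $X$ or, if $\Gamma=F$, on the Cayley tree with edges of length $\log3$. Put $|h|=d(o,ho)$ for a base point $o$. The number of $h$ with $|h|\le T$ is comparable to $e^T$. The set $\mathcal C_L$ of primitive conjugacy classes with length in $(L/2,L]$ has cardinality comparable to $e^L/L$, and asymptotic to it for surfaces \cite{Bus}. The other classes of length at most $L$ form an exponentially small proportion.

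A geodesic segment \emph{carries} $u\in\Gamma$ if, for some $h\in\Gamma$, it passes within a fixed large distance of $ho$ and then of $huo$. This distance depends only on the action.

\begin{lemma}\label{lm:count}
Let $u,u'\ne1$ and $1\le T\le L/2$. The following bounds hold for proportions in $\mathcal C_L$.
\begin{itemize}
\item[(a)] The geodesics carrying $u$: $O(Le^{-|u|})$. Those carrying $u$ and $u'$ along segments with bounded overlap and at distance at most $T$: $O(LTe^{-|u|-|u'|})$.
\item[(b)] The geodesics having a segment of length $T$ that does not carry $u$: $O(L|u|e^{|u|}/T^2)$. For fixed $u$ this proportion is also $O(Le^{-\kappa T})$ with $\kappa=\kappa(u)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), cut the geodesic at the ends of the given segments and count the group elements representing the gaps.

For (b), let $\mathcal A$ be the set of $h$ with $|h|=T+O(1)$ such that $[o,ho]$ does not carry $u$. For each integer $s\in[0,T]$ cut $h=h_1h_2$ at time $s$. Since the action is non-elementary, there are $b,b'$ in a fixed finite set such that $h'=h_1bub'h_2$ has $|h'|=T+|u|+O(1)$. The pair $(h',s)$ determines $h$ up to boundedly many choices. If two pairs $(h,s)$ give the same $h'$, their values of $s$ differ by $O(|u|)$, since otherwise $h$ would carry the other copy of $u$. Hence $\#\mathcal A=O(e^T|u|e^{|u|}/T)$.

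A segment of length $T$ has about $T/2$ subsegments of length $T/2$ starting at integer times. Counting geodesics with such a marked subsegment gives the first bound. For the second, cut the segment into pieces of a large fixed length $T_0$; each piece has $O(e^{T_0}/T_0)$ possibilities.
\end{proof}

\section{Colliding holes along an arc of vanishing $\lambda$-length}\label{s:gates}

\subsection{Qualitative description}

Write a cyclically reduced word that is not a power of $a$ as $w=\prod_{i=1}^m a^{k_i}t^{e_i}$ with $e_i=\pm1$. Its \emph{arcs} are the subwords $t^{e_{i-1}}a^{k_i}t^{e_i}$, and $k_i$, which may be zero, is the \emph{exponent} of the arc. Distances along $w$ are counted in arcs.

\begin{definition}
An \emph{$n$-gate} is an arc $ta^nt$ or $t^{-1}a^{-n}t^{-1}$. The \emph{$n$-shift} is the automorphism $t\mapsto ta^{-n}$, $a\mapsto a$.
\end{definition}

The shift keeps the signs $e_i$, replaces $k_i$ by $k_i-n(e_{i-1}+e_i)/2$, and commutes with $V$. After it the gates are $t^{\pm2}$ and all other arcs have nonzero exponents. We shall let $t$ tend to the nilpotent matrix $J_0$, so that the gates are exactly the arcs whose factors in \eqref{eq:CM} vanish. In the next order each gate contributes a difference of two continued fractions, built from the letters on its two sides.

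\subsection{Limiting matrices, rays and the gate function}

Let $K=\CC(x)$ with $x=e^\the\relax$\ignorespaces{}${}^{\theta}$, and let $\OO=K[[\sqrt\eps\,]]$, with valuation $v(\eps)=1$. The sign $\doteq$ denotes equality up to a factor $1+O(\eps)$. Put
\[
\lambda_k=\sinh k\theta,\qquad y_k=\coth k\theta,\qquad\text{so that}\quad y_k-y_h=\frac{\lambda_{h-k}}{\lambda_k\lambda_h}.
\]
For $\sigma\in\OO$ we evaluate shifted words in the projective representation
\begin{equation}\label{eq:rep}
a=\begin{pmatrix}\cosh\theta&\sinh\theta\\ \sinh\theta&\cosh\theta\end{pmatrix},\qquad
t^{e}=\begin{pmatrix}1&e\sigma\\0&1\end{pmatrix}J\begin{pmatrix}1&e\sigma\\0&1\end{pmatrix}.
\end{equation}
For a gate we use the representative of determinant one
\[
t^{2e}=\begin{pmatrix}1-2\eps\sigma^2&2e\sigma(1-\eps\sigma^2)\\-2e\eps\sigma&1-2\eps\sigma^2\end{pmatrix}.
\]
As a M\"obius map it preserves $\OO$, and $t^{2e}z-t^{2e}z'\doteq z-z'$ there. Define the \emph{gate function}
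\[
\Delta(z_-,z_+)=t^2z_+-z_-\equiv2\sigma+z_+-z_-\pmod\eps .
\]

For a matrix $U$ with lower left entry $c(U)\ne0$ set
\[
z(U)=U(\infty),\qquad z^*(U)=U^{-1}(\infty),\qquad \omega(U)=\det U/c(U)^2 .
\]
Then $U(z)=z(U)-\omega(U)/(z-z^*(U))$. For $U=a^k$ these three quantities are $y_k$, $-y_k$ and $\lambda_k^{-2}$. Writing $\langle z^*|H|z\rangle=(1,-z^*)H(z,1)^{\mathrm T}$, we have
\begin{align}
c(UHU')&=c(U)\,c(U')\,\langle z^*(U)|H|z(U')\rangle,\label{eq:glue}\\
\tr(HU)&=c(U)\bigl(\langle z^*(U)|H|z(U)\rangle-\omega(U)H_{21}\bigr).\label{eq:trace}
\end{align}
For $z,z^*\in\OO$, the bracket is $\doteq-1$ if $H=t^{\pm1}$. It is $\doteq\Delta(z^*,z)$ if $H=t^2$ and $\doteq-\Delta(z,z^*)$ if $H=t^{-2}$.

Suppose that $z(U),z^*(U),z,z'\in\OO$. Since $t^ez=e\sigma-1/(\eps(z+e\sigma))$, we get $Ut^ez=z(U)+O(\eps\,\omega(U))$ and
\begin{equation}\label{eq:diff}
Ut^ez-Ut^{e'}z'\doteq\eps\,\omega(U)\,E,\qquad
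E=\begin{cases}z-z',&e=e',\\ \Delta(z',z),&e=-e'=1,\\ -\Delta(z,z'),&e=-e'=-1.\end{cases}
\end{equation}
The last two cases follow from the first by writing $t=t^{-1}t^2$.

A \emph{ray} is an infinite word $\xi=a^{k_1}t^{e_1}a^{k_2}\cdots$ with all $k_i\ne0$. Each $a^kt^e$ contracts $\OO$, so $\xi$ defines a point $z(\xi)\in\OO$, and $z(\xi)\equiv y_{k_1}\pmod\eps$. Two rays \emph{agree for $r$ steps} if they share $k_1,e_1,\dots,e_{r-1},k_r$. Their points are then congruent modulo $\eps^r$.

A gate $t^2$ gives a pair of rays $\xi=(\xi_-,\xi_+)$. Here $\xi_+$ spells the word following it, and $\xi_-$ spells the inverse of the word preceding it. Both are read up to the next gate and continued arbitrarily. For a gate $t^{-2}$ we first invert the word. We write $\Delta(\xi)=\Delta(z(\xi_-),z(\xi_+))$. The \emph{mirror image} of $\xi$ is $(\iota\xi_+,\iota\xi_-)$; it is the pair of the same gate in the reversed word. As $z(\iota\xi_\pm)=-z(\xi_\pm)$, mirroring changes $\Delta$ only by a factor $1+O(\eps)$.

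\subsection{Marked gates}

From now on, fix integers $M\ge10$ and $R\ge20M$.

\begin{definition}\label{def:marked}
An $n$-gate of the unshifted word $w$ is \emph{marked} if it is the middle arc of a subword
\begin{equation}\label{eq:pattern}
t\,a^{-\nu}\,t\,a^n\,t\,a^{-2\nu}\,t,\qquad 1\le\nu\le n/2,
\end{equation}
and the $R$ further arcs on each side have exponents of absolute value less than $\nu$.
\end{definition}

After the shift, the rays $\xi_+$ and $\xi_-$ of a marked gate begin with the exponents $p=-n-2\nu$ and $q=n+\nu$. These and the next $R$ exponents $k$ of either ray satisfy
\begin{equation}\label{eq:pq}
0<|k|<|q|<|p|<2|q|,\qquad |k|\ne|p|-|q|.
\end{equation}

\begin{lemma}\label{lm:short}
Let $\xi$ come from a marked gate, and suppose that $v(\Delta(\xi))\ge R'$, where $1\le R'\le R$. Let $\eta$ be any pair of rays. Let $r$ be the largest number of steps for which $\eta$ or its mirror image agrees with $\xi$ on both sides. If $r<R'$, then $v(\Delta(\eta))=r$.

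If, moreover, the first $r+1$ exponents of the four rays are at most $B'$ in absolute value, then the leading coefficient of $\Delta(\eta)$ has degree at most $16B'(r+1)$ as a rational function of $x$.
\end{lemma}

\begin{proof}
Let $\ord_h$ denote the order at $x=e^{\pi i/|h|}$. If $h\mid k$, then at this point $\lambda_k$ has a simple zero and $y_k$ has a simple pole with residue $1/k$ in $\theta$. Otherwise $\lambda_k$ is a unit and $y_k$ is regular there. In particular the functions $y_k=-y_{-k}$, $k>0$, are linearly independent. By assumption, $2\sigma\equiv y_q-y_p\pmod\eps$.

If $\eta_+,\eta_-$ begin with $p',q'$, then $\Delta(\eta)\equiv y_{p'}-y_{q'}-y_p+y_q$. This vanishes only for $(p',q')=(p,q)$ or $(-q,-p)$, which settles the case $r=0$.

Let $r\ge1$, and replace $\eta$ by its mirror image if necessary. On a side where the agreement is longer than $r$, we have $z(\eta_\pm)-z(\xi_\pm)=O(\eps^{r+1})$. On a side where it is exactly $r$, formula \eqref{eq:diff} gives
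\[
z(\eta_\pm)-z(\xi_\pm)=\eps^r\Lambda_\pm^{-2}E_\pm+O(\eps^{r+1}).
\]
Here $\Lambda_\pm$ is the product of $\lambda_{k_i}$ over the first $r$ exponents of $\xi_\pm$, and $E_\pm$ has one of the forms
\[
\pm(y_k-y_l)\quad(l\ne k),\qquad\qquad \pm(y_k-y_l)\pm(y_p-y_q),
\]
with $k,l$ the next exponents of $\xi_\pm,\eta_\pm$. Both forms are nonzero by \eqref{eq:pq}. Each term $\Lambda_\pm^{-2}E_\pm$ has degree at most $4B'r+8B'$. So it only remains to exclude the cancellation
\begin{equation}\label{eq:tie}
\Lambda_+^{-2}E_+=\Lambda_-^{-2}E_- .
\end{equation}

By \eqref{eq:pq}, $\ord_p\Lambda_+=\ord_q\Lambda_-=1$ and $\ord_p\Lambda_-=\ord_q\Lambda_+=0$. Since the poles of $E_\pm$ are simple, \eqref{eq:tie} implies
\begin{equation}\label{eq:orders}
\ord_pE_+=\ord_pE_-+2\ge1,\qquad \ord_qE_-=\ord_qE_++2\ge1 .
\end{equation}
If $E_+$ has the second form, the pole of $y_p$ must be cancelled by that of $y_l$. Comparing residues, $l=\pm p$ and these two terms cancel identically. The same holds for $E_-$ with $q$ in place of $p$. Hence in all cases
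\[
E_+=\pm\frac{\lambda_{h-k}}{\lambda_k\lambda_h},\qquad E_-=\pm\frac{\lambda_{h'-k'}}{\lambda_{k'}\lambda_{h'}},
\]
where $k,k'$ satisfy \eqref{eq:pq}. Such functions have at most simple zeros at roots of unity. So \eqref{eq:orders} forces $\ord_pE_+=\ord_qE_-=1$ and $\ord_qE_+=-1$. Therefore
\[
p\mid h-k,\qquad q\nmid h',\qquad q\mid h .
\]
If $|h|\ge2|q|$, then $\ord_h\Lambda_\pm=0$ and $\ord_hE_+=-1$. Thus $\ord_hE_-=-1$ and $h\mid h'$, contradicting $q\nmid h'$. If $|h|=|q|$, then $0<|h-k|<2|p|$. Thus $|h-k|=|p|$ and $|k|=|p|-|q|$, contradicting \eqref{eq:pq}.
\end{proof}

\subsection{Passing through other gates}

Call a gate \emph{shallow} at $\sigma$ if its pair of rays has $v(\Delta)<M$. This depends only on the first $M$ steps of the rays and on $\sigma$ modulo $\eps^M$.

\begin{lemma}\label{lm:pass}
Let $U=U_0t^{\pm2}U_1\cdots t^{\pm2}U_s$, where each $U_j$ is free of gates and begins and ends with a nonzero power of $a$. Let $u$ and $u_j$ be the numbers of letters $t^{\pm1}$ in $U$ and $U_j$. If $s\ge1$, assume that all $u_j\ge10M$ and that all gates are shallow. Then $z(U),z^*(U)\in\OO$ and $u/2\le v(\omega(U))\le u$, and
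\[
z(U)\equiv z(U_0)\bmod\eps^{u_0-M},\qquad z^*(U)\equiv z^*(U_s)\bmod\eps^{u_s-M}.
\]
The leading term of $c(U)$ depends only on $\sigma$ modulo $\eps^M$.
\end{lemma}

\begin{proof}
For $s=0$, formula \eqref{eq:glue} gives $c(U)\doteq\pm\prod\lambda_{k_i}$, as in \eqref{eq:CM}, while $\det U=\eps^u$.

For $s\ge1$ write $U=U_0t^{2e}U'$. By induction $z(U')\equiv z(U_1)$ modulo $\eps^M$, so $d=v(t^{2e}z(U')-z^*(U_0))$ is less than $M$. Then $v(z(U)-z(U_0))=u_0-d$, and \eqref{eq:glue} gives $v(\omega(U))=u_0+v(\omega(U'))-2d$. Each gate thus lowers $v(\omega(U))$ from $u$ by at most $2M+2$. Formula \eqref{eq:glue} also gives the last assertion. The statements about $z^*$ follow by inversion.
\end{proof}

\section{Typical words and their reconstruction}\label{s:typ}

\subsection{Typical words}

Fix further positive integers $G\ge10^4R$, $B$, $n_0$ and $n_1$.

\begin{definition}\label{def:typ}
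A cyclic word $w$ with $m\ge G$ arcs is \emph{typical} if the following conditions hold.
\begin{itemize}
\item[(T1)] All exponents are at most $B$ in absolute value. No string of $M-2$ consecutive arcs occurs twice in the four cyclic words of $Vw$ taken together.
\item[(T2)] Arcs with $|k_i|\ge n_0$ are at least $G$ apart. Arcs with $|k_i|\ge n_1$ are at least $3R$ apart.
\item[(T3)] There is a marked $n_0$-gate. Any $G/200$ consecutive arcs include a marked $n$-gate for each $n\in\{n_1,n_1+1,n_1+2\}$.
\item[(T4)] After the $n_0$-shift, for any two disjoint strings of at least $R$ consecutive arcs there is a prime $\varpi$ such that their numbers of exponents divisible by $\varpi$ differ by more than $32BM$.
\end{itemize}
\end{definition}

\begin{theorem}\label{th:rec}
If $w$ and $w'$ are typical and $w\sim w'$, then $w'\in Vw$.
\end{theorem}

In the rest of this section $w$ and $w'$ are as in the theorem.

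\subsection{The branch point attached to a marked gate}

\begin{proposition}\label{pr:root}
Take a marked $n$-gate of $w$, where $n\in\{n_0,n_1,n_1+1,n_1+2\}$, and write the shifted word as $t^2W$, starting at this gate. After applying an element of $V$, the shifted $w'$ can be written as $t^2W'$ in such a way that the rays $\xi,\xi'$ of the two displayed gates agree for $R$ steps on both sides. Moreover, for some $\sigma\in\OO$, all gates in $W$ and $W'$ are shallow and
\begin{equation}\label{eq:main}
z(W)-z(W')\doteq z^*(W)-z^*(W')+O(\eps^{G/5}).
\end{equation}
\end{proposition}

\begin{proof}
As a function of $\sigma$, we have $\Delta_\sigma(\xi)-\Delta_{\sigma'}(\xi)\doteq2(\sigma-\sigma')$. Hence $\Delta_{\sigma_0}(\xi)=0$ for some $\sigma_0\in\OO$. Let $\sigma=\sigma_0+\eps^M\tau$ with $\tau\in\OO$. By (T1) and Lemma~\ref{lm:short} with $R'=M$, all other gates of $w$ are shallow. By (T2), Lemma~\ref{lm:pass} applies to $W$, and the leading term $c_0$ of $c(W)$ does not depend on $\tau$.

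By \eqref{eq:trace}, $\tr(t^2W)=c(W)f$, where
\[
f\doteq\Delta(z^*(W),z(W))+O(\omega(W)),\qquad\text{so that}\quad f\equiv2\eps^M\tau\pmod{\eps^{M+1}}.
\]
Consider the polynomial
\[
P(\tau)=\frac{\tr(t^2W)-2\sqrt{\det W}}{c_0\,\eps^M},
\]
in which $\det W$ is a power of $\eps$. We have $P(\tau)\equiv2\tau$ modulo $\sqrt\eps$ for every $\tau\in\OO$. As $K$ is infinite, $P$ has coefficients in $\OO$ and reduces to $2\tau$. By Hensel's lemma it has a simple root in $\OO$. Fix the corresponding $\sigma$.

After normalising the matrices to $SL_2$, this $\sigma$ is a simple root of $\tr w-2$, hence of $D_w$. By Lemma~\ref{lm:fields}(ii), $D_wD_{w'}$ is the square of a polynomial in $\sigma$. Therefore $(\tr w')^2=4$ at $\sigma$.

Suppose that all gates of $w'$ were shallow. Cut $w'=t^eU$ at a letter far from the gates. Then \eqref{eq:trace} and Lemma~\ref{lm:pass} give $(\tr w')^2\doteq1/(\eps\,\omega(U))$, which has negative valuation. So some gate of $w'$ is not shallow. By Lemma~\ref{lm:short}, after applying an element of $V$, this gate is $t^2$ and its rays $\xi'$ agree with $\xi$ for $M$ steps. By (T1) for $w'$, its other gates are shallow. This defines $W'$.

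Now $f^2=4\,\omega(W)$, so $v(f)\ge(m-2)/4\ge G/5$, and likewise for $W'$. Thus $\Delta(z^*(W),z(W))$ and $\Delta(z^*(W'),z(W'))$ are both $O(\eps^{G/5})$. Subtracting them gives \eqref{eq:main}. By Lemma~\ref{lm:pass} it also follows that $\Delta(\xi)$ and $\Delta(\xi')$ are $O(\eps^R)$. Lemma~\ref{lm:short} with $R'=R$ then gives agreement for $R$ steps.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rec}}

We begin with an observation in the setting of Proposition~\ref{pr:root}. Suppose that $W$ and $W'$ agree for exactly $r$ steps from the left, and that neither word has an $n$-gate within $12M$ of the point where they part. Write $W=Ut^eY$ and $W'=Ut^{e'}Y'$, with $U$ the common part. Then \eqref{eq:diff} applies, and
\begin{equation}\label{eq:end}
z(W)-z(W')\doteq\eps\,\omega(U)E,\qquad v(\eps\,\omega(U))\le r,\quad v(E)<M .
\end{equation}
Indeed, if $e=e'$, then $Y$ and $Y'$ begin with different exponents and $E$ is a unit. If $e\ne e'$, then modulo $\eps^M$ the quantity $\pm E$ is the gate function of the pair of rays spelled by $Y$ and $Y'$. By (T1), neither $Y$ nor $\iota Y$ agrees with $\xi_+$ or $\xi_-$ for $M$ steps, so Lemma~\ref{lm:short} applies. Shifted exponents are at most $2B$ in absolute value, so in both cases the leading coefficient of $E$ has degree at most $32BM$. The same statements hold for $z^*$, reading from the right.

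\smallskip
\emph{Step 1: a long common string.} Apply the proposition to a marked $n_0$-gate. Let $r_\pm\ge R$ be the numbers of steps of agreement on its two sides, and put $r=\min(r_+,r_-)$. We claim that $r\ge G/10$.

Suppose not. By (T2), neither word has another $n_0$-gate closer than $G$ to the chosen one. So on a side with $r_\pm\le r+M$, the corresponding difference in \eqref{eq:main} has valuation in $[r_\pm,r_\pm+M)$. Its leading coefficient is $\Lambda_\pm^{-2}C_\pm$, where $\Lambda_\pm$ is the product of the $\lambda_k$ over the $r_\pm$ common exponents and $\deg C_\pm\le32BM$. On a side with $r_\pm>r+M$, the valuation exceeds $r+M$.

Since $r+M<G/5$, equation \eqref{eq:main} forces both $r_\pm\le r+M$ and
\[
\Lambda_+^2/\Lambda_-^2=C_+/C_- .
\]
The right side has degree at most $64BM$. By (T4), the left side has a zero or pole of order greater than $64BM$ at $x=e^{\pi i/\varpi}$. This contradiction proves the claim.

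\smallskip
\emph{Step 2: the common string has no end.} Align the bi-infinite periodic words of $w$ and $w'$ along the string just found, and suppose that their agreement stops on the right at a position $j$.

Let $n\in\{n_1,n_1+1,n_1+2\}$. By (T3), choose a marked $n$-gate of $w$ at distance between $G/200$ and $G/100$ to the left of $j$, and apply the proposition to it. By (T1) for $w'$, the resulting alignment is the one we already have. To the left of this gate the two words agree for at least $G/10$ arcs. Hence $W$ and $W'$ have a common suffix $t^eU$, cut far from the gates, in which $U$ has at least $G/20$ letters $t^{\pm1}$. Lemma~\ref{lm:pass} and \eqref{eq:diff}, applied to the inverse words, give
\[
v\bigl(z^*(W)-z^*(W')\bigr)\ge G/40 .
\]
By \eqref{eq:main}, also $v(z(W)-z(W'))\ge G/40$. If no $n$-gate lay within $12M$ of $j$, then \eqref{eq:end} would bound this valuation by $G/100+M+1$. So $w$ or $w'$ has an $n$-gate that close to $j$.

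This holds for three values of $n$, and there are only two words. One word therefore has two arcs with $|k_i|\ge n_1$ at distance at most $24M+2<3R$, contrary to (T2).

Thus the periodic words agree on a half-line and so coincide. By (T1) neither $w$ nor $w'$ is a proper power, and hence $w'=w$ in this alignment.\qed

\section{Combinatorial description of almost all closed geodesics}\label{s:count}

Put $N=\lceil\log^3L\rceil$ and $Q=\lceil\log^7L\rceil$. In this section, \emph{almost all} means all but a proportion $O(L^{-\kappa})$ of $\mathcal C_L$. Constants may depend on $X$.

\subsection{From a surface group to $F$}\label{ss:dict}

Let $\beta=ata^{-1}t^{-1}$. The group of genus two is the double $\Gamma_2=F_0*_\beta F_1$ of $F$. Define $\varphi:\Gamma_2\to F$ to be the identity on $F_0$ and conjugation by $\beta^N$ on $F_1$.

The automorphism $h\mapsto ta\,\iota(h)(ta)^{-1}$ of $F$ fixes $\beta$. Applied to both factors, it gives the hyperelliptic involution, which $\varphi$ thus intertwines with $\iota$ on conjugacy classes. Let $\Gamma_2^+$ be the corresponding extension of $\Gamma_2$ of index two.

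Identify $\pi_1(X)$ with the kernel $\Gamma$ of the map $\Gamma_2\to\mathbb Z/(g-1)$ that sends the generator $t$ of $F_1$ to $1$ and the other three generators to $0$. Then $\Gamma$ is normal in $\Gamma_2^+$, contains both copies of $a$, and is mapped onto $F$ by $\varphi$. The metric of $X$ need not be pulled back from genus two. Let $\varrho$ be the least length on $X$ of a lift of either copy of $a$.

Choose a shortest element in each nontrivial double coset of the malnormal subgroup $\langle\beta\rangle$ of $F$. A class $\gamma$ that is not conjugate into a factor has a cyclically unique normal form $b_1\beta^{m_1}\cdots b_{2s}\beta^{m_{2s}}$, where the $b_i$ are chosen elements taken alternately in $F_0$ and $F_1$. Then
\begin{equation}\label{eq:phi}
w=\varphi(\gamma)=b_1\beta^{m_1+N}b_2\beta^{m_2-N}\cdots .
\end{equation}
The normal form spells a uniform quasi-geodesic. Indeed, the axis of $\gamma$ crosses uniformly separated lifts of $\beta$, and passes within bounded distance of the feet of their successive common perpendiculars.

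Call $\gamma$ \emph{short} if all the word lengths of the $b_i$ and all $|m_i|$ are at most $N/10$. Distinct translates of the axis of $\beta$ in the Cayley tree have bounded overlap. So only boundedly many letters cancel at each $b_i$ in \eqref{eq:phi}, and for short $\gamma$ the displayed powers of $\beta$ are recognised in $w$ as the maximal subwords of $\beta^{\pm\infty}$ longer than $N$. Consequently:
\begin{itemize}
\item[(D1)] For short $\gamma$, a subword of $w$ determines the corresponding part of the normal form, apart from its ends. The whole of $w$ determines $\gamma$ up to conjugacy in $\Gamma_2$.
\end{itemize}
As $\beta^{\pm\infty}$ contains no square of a letter, we also have:
\begin{itemize}
\item[(D2)] A power $a^k$ in $w$ with $|k|\ge4$ lies in some $b_i$, apart from at most one letter at each end. It prescribes, up to boundedly many choices, a segment of $\gamma$ of length at least $\varrho|k|-O(1)$.
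\item[(D3)] Let $A$ be a large constant, and let $u\in F$ begin and end with $t^{\pm1}$. If the axis of $\gamma$ carries a lift of the path $a^Aua^A$ in $F_0$ or $F_1$, then $u$ occurs in some $b_i$ from that factor, and hence in $w$.
\end{itemize}
To see (D3), note that a lift of $\beta$ stays near a power of $a$ only for a bounded time. So the axis follows both copies of $a^A$ inside a single $b_i$. Being a path in a tree, this $b_i$ contains everything between them.

By Lemma~\ref{lm:count}(b), for almost all $\gamma$ every segment of length $\log^2L$ carries each member of any fixed finite list of such paths, taken in both factors. Such $\gamma$ and their hyperelliptic images are short. Moreover, a segment of length $T$ then corresponds to between $T/Q-1$ and $Q(T+1)$ arcs of $w$.

For $\Gamma=F$ acting on its tree we put $w=\gamma$ and $\varrho=\log3$. The corresponding statements are then immediate.

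\subsection{Almost all geodesics give typical words}

\begin{proposition}\label{pr:typ}
The parameters of Definition~\ref{def:typ} can be chosen, depending on $L$, so that $w$ is typical for almost all $\gamma\in\mathcal C_L$.
\end{proposition}

\begin{proof}
Fix $0<\delta_1\ll\delta_2\ll\delta_3\ll\delta_4\ll\delta_5\ll1$, each being a sufficiently small multiple of the next. Ignoring integer parts, set
\begin{gather*}
B=\log^2L,\qquad M=\log^6L,\qquad R=L^{\delta_1},\qquad G=L^{1-\delta_3},\\
\varrho\nu_0=\delta_2\log L,\qquad\varrho\nu_1=\delta_5\log L .
\end{gather*}
Lift the pattern \eqref{eq:pattern} with parameters $(n_i,\nu_i)$ so that its middle power runs along the shortest lift of $a$. Its length is then $\varrho n_i+O(\nu_i)$. Choose $n_0$ and $n_1$ so that these lengths are, up to $O(1)$, equal to $(1-\delta_1)\log L$ and $(1-\delta_4)\log L$. Then $\varrho n_0\ge(1-C\delta_2)\log L$ and $\varrho n_1\ge(1-C\delta_5)\log L$ for a constant $C$. Clearly $m\ge G$.

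\smallskip
\emph{Conditions} (T2) \emph{and} (T3). Lemma~\ref{lm:count}, together with (D2) and (D3), bounds the proportions of the bad events as follows, up to powers of $\log L$.
\begin{center}
\begin{tabular}{ll}
no pattern with $n=n_0$ & $L^{-\delta_1}$\\
some such pattern is not marked & $L^{2\delta_1-\delta_2}$\\
two arcs with $|k_i|\ge n_0$ closer than $G$ & $L^{2C\delta_2-\delta_3}$\\
$G/200$ consecutive arcs miss one of the other three patterns & $L^{2\delta_3-\delta_4}$\\
some such pattern is not marked & $L^{\delta_4+\delta_1-\delta_5}$\\
two arcs with $|k_i|\ge n_1$ closer than $3R$ & $L^{\delta_1+2C\delta_5-1}$
\end{tabular}
\end{center}
All the exponents are negative.

\smallskip
\emph{Condition} (T1). The bound on exponents follows from Lemma~\ref{lm:count}(a). A repeated string gives two \emph{disjoint} strings of at least $M/10$ arcs of $w$ that correspond under an element of $V$. To see this, suppose that the two occurrences overlap. If they run in opposite directions, take a part lying on one side of the centre of reflection. If they run in the same direction, they differ by a nonzero shift, since $\iota$ changes every letter, and we pass to a suitable multiple of this shift.

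By (D1), a segment of $\gamma$ of length at least a constant times $\log^3L$ is then determined by the rest of $\gamma$, up to polynomially many choices in $L$. The proportion of such $\gamma$ is smaller than any negative power of $L$.

\smallskip
\emph{Condition} (T4). Fix distinct primes $\varpi_1,\dots,\varpi_d\ge5$ with $d>100/\delta_1$. By Subsection~\ref{ss:dict}, we may assume that any $Q^3$ consecutive arcs include $ta^4t^{-1}$.

Mark two disjoint strings $I,I'$ of at least $R$ arcs. Divide the first $R$ arcs of $I$ into blocks of $Q^3$ arcs, keep every second block, and assign the primes to the kept blocks cyclically. In a block with prime $\varpi$, the \emph{site} is the first arc equal to $ta^4t^{-1}$ or $ta^\varpi t^{-1}$. \emph{Switching} a site exchanges these two arcs.

By (D2), a switch alters a power of $a$ inside one $b_i$, and produces another short class of $\Gamma$. It does not move the sites, and the shift does not affect these arcs. The marked classes under consideration therefore lie in disjoint cubes, the vertices of a cube being the states of its sites. All classes in these cubes have length at most $2L$.

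On a cube, the Fuchsian matrix of $\gamma$ has the form $X_1H_1\cdots X_sH_s$. Here $H_i$ is bounded and depends only on the state of the $i$th site, while $X_i$ is fixed and has norm at least $e^{Q}$. Each $X_i/\|X_i\|$ is within $e^{-Q}$ of a matrix of rank one. So, as in \eqref{eq:CM}, the trace factorises into one factor for each site, with relative error $O(Re^{-Q})$. The normalised factors are bounded away from $0$ and $\infty$, because normal forms are uniform quasi-geodesics. Thus, up to a bounded factor, the weight $e^{-\ell(\gamma)}$ on the cube is proportional to a product measure in which both states of each site have probability bounded below.

Under this measure, the numbers of exponents in $I$ divisible by $\varpi_1,\dots,\varpi_d$ are independent. Each is a constant plus a sum of at least $R/(4dQ^3)$ independent Bernoulli variables, so its atoms have mass $O(\sqrt{Q^3/R}\,)$. The corresponding numbers for $I'$ are constant on the cube. Hence (T4) fails for $(I,I')$ on a fraction
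\[
O\Bigl(\bigl(BM\sqrt{Q^3/R}\,\bigr)^{d}\Bigr)=O(L^{-20})
\]
of the weight of the cube. There are $O(L^5)$ markings, and $\sum_{\ell(\gamma)\le2L}e^{-\ell(\gamma)}=O(L)$. The classes violating (T4) therefore have total weight $O(L^{-14})$, and their number in $\mathcal C_L$ is $O(e^LL^{-14})$.
\end{proof}

\subsection{Proof of Theorem B}

Words with the same trace polynomial have the same cyclic length. Indeed, by \eqref{eq:CM}, after a shift creating no gates, the number of letters $t^{\pm1}$ is the order of the pole of $(\tr w)^2$ at $\eps=0$. The same applies to $a$.

By Theorem~\ref{th:rec}, the typical words with a given trace polynomial form a single $V$-orbit, which has four elements by (T1). Each non-typical word thus shares its trace with at most four typical ones. By Proposition~\ref{pr:typ}, almost all words are typical and share their trace with no non-typical word. Finally, the classes of length exactly $n$ number $(1+o(1))3^n/n$, a positive proportion of those of length at most $n$.\qed

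\subsection{Proof of Theorem A}

The finite group $\Gamma_2^+/\Gamma$ acts on the curves of $X$ through a finite group $\mathcal D$ of mapping classes. Discard the exceptional geodesics of Subsection~\ref{ss:dict} and Proposition~\ref{pr:typ}. If two remaining ones satisfy $\gamma\sim\gamma'$, then Lemma~\ref{lm:fields}(ii), Theorem~\ref{th:rec} and (D1) show that
\begin{equation}\label{eq:deck}
\gamma'=f\gamma\quad\text{as unoriented curves, for some } f\in\mathcal D .
\end{equation}
For $g=2$, the group $\mathcal D$ is generated by the hyperelliptic involution, and Lemma~\ref{lm:fields}(i) finishes the proof.

Let $g\ge3$. Changing the identification of $\pi_1(X)$ with $\Gamma$ conjugates $\mathcal D$. A finite normal subgroup of the mapping class group commutes with a power of every Dehn twist. It therefore fixes every simple closed curve, so it is central and hence trivial \cite{FM}. Thus finitely many conjugates $\mathcal D_j$ have trivial intersection. Discard the exceptional geodesics for each of them, so that \eqref{eq:deck} holds with some $f_j\in\mathcal D_j$ for every $j$.

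We claim that a fixed mapping class $f\ne1$ moves almost every unoriented $\gamma$. By Lemma~\ref{lm:count}(b), almost every $\gamma$ carries a high power of a fixed filling geodesic, so it fills and has finite stabiliser. This covers $f$ of infinite order.

If $f$ has finite order, realise it as an orientation-preserving isometry of some hyperbolic metric. It then acts on any invariant geodesic as a reflection or as a nontrivial rotation of bounded order. So a fixed fraction of an invariant $\gamma$ is determined by the rest, up to polynomially many choices, and such $\gamma$ form an exponentially small proportion. This proves the claim.

Discard the geodesics fixed by a nontrivial element of one of the finite sets $\mathcal D_i\mathcal D_j$. If $\gamma\sim\gamma'$ both remain, then all the $f_j$ coincide and hence are trivial. The remaining geodesics are thus pairwise inequivalent. By Lemma~\ref{lm:fields}(i) and the genericity of $X$, their lengths are linearly independent over $\QQ$.\qed

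\section{Conclusion}

The leading term of a collision retains only the product of the $\lambda$-lengths of a curve. We have shown that the branch points near the zeros of this product restore the order of the arcs for almost every curve. As a result, length coincidences of Horowitz--Randol type involve only a vanishing proportion of the geodesics of a generic closed surface, and removing a vanishing proportion destroys all rational relations other than the hyperelliptic ones.

We do not bound the multiplicities of the discarded geodesics. In particular, we do not determine the mean square multiplicity, which governs the energy variance in Berry's prediction for a fixed generic surface; see \cite{RW}. Nor do we decide whether all distinct primitive lengths of a generic surface are rationally independent. Both questions would require an analysis of words in which gates cluster.

\end{document}
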